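\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Stability estimates without a priori bounds in determination of a simple surface from its boundary distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(M,g)$ and $(M',g')$ be simple Riemannian surfaces with common boundary $\Gamma$ and boundary distance functions $d$ and $d'$. We prove that, if $d'^2$ is close to $d^2$ in $C^{2k+15}(\Gamma\times\Gamma)$, then there is a diffeomorphism $\beta: M\to M'$ fixing $\Gamma$ such that $\|\beta^*g'-g\|_{C^k}\le C\|d'^2-d^2\|_{C^{2k+15}}$. The constant and the required closeness depend only on $(M,g)$ and $k$. No bound on the curvature or on any norm of $g'$ is assumed. Consequently, the determination of a simple surface from its boundary distances is continuous in the $C^\infty$ topology. The same estimate holds for the scattering relation, and in that case $(M',g')$ need not be assumed simple.
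\end{abstract}

\noindent{\bf Keywords:} boundary rigidity, simple surfaces, stability estimates, holomorphic first integrals, holomorphic discs.

\section{Introduction}
In this paper, a {\it surface} is a smooth compact connected two-dimensional Riemannian manifold with boundary. It is {\it simple} if its boundary is strictly convex, all its geodesics have finite length, and it has no conjugate points. A simple surface $(M,g)$ is a disc, any two of its points are joined by a unique geodesic, and the squared distance is smooth on $M\times M$ (see \cite[Chapter 3]{PSU}). Let $d$ be the restriction of the distance to $\Gamma\times\Gamma$, where $\Gamma=\partial M$. The {\it boundary rigidity problem}, posed by Michel \cite{Mi}, is to recover $(M,g)$ from $d$. Pestov and Uhlmann \cite{PU} proved that $d$ determines a simple surface up to an isometry fixing $\Gamma$. The recent preprint \cite{New} extends uniqueness, for scattering data, to non-trapping surfaces with conjugate points.

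The {\it stability} question is whether two simple surfaces with close boundary distances have to be close. The known answers are of two kinds.

The answers of the first kind are conditional. Stefanov and Uhlmann \cite{SU} estimate the difference of two metrics by a power of $\|d'-d\|_{C^0}$, provided that the metrics are already close and lie in a bounded subset of $C^l$ with large $l$. Their theorem applies to all simple surfaces in view of \cite{Sh}. Local rigidity theorems, such as \cite{CGL}, also start from the closeness of the metrics. These hypotheses concern the unknown metric and cannot be checked from the data. They exclude by assumption a small region of very large curvature that is almost invisible from the boundary.

The answers of the second kind need no bounds on the unknown metric, but they cover special situations and give weak conclusions. Mukhometov's inequality \cite{Mu1,Mu2} estimates the $L^2$ difference of two metrics in a {\it given conformal class}. Ivanov \cite{Iv} proved that a manifold is Gromov--Hausdorff close to a convex {\it Euclidean} region if their boundary distance functions are $C^1$-close. To our knowledge, it was not known whether closeness of the data alone, in any norm, implies closeness of general simple surfaces, or whether it implies a curvature bound even near the Euclidean disc. We prove both.

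\begin{theorem}\label{main}
Let $(M,g)$ be a simple surface with boundary $\Gamma$, let $k\ge0$ be an integer, and put $m=2k+15$. There are $\varepsilon,C>0$, depending only on $(M,g)$ and $k$, with the following property. If $(M',g')$ is a simple surface with boundary $\Gamma$ and
$$\delta:=\|d'^2-d^2\|_{C^m(\Gamma\times\Gamma)}\le\varepsilon,$$
then there is a diffeomorphism $\beta: M\to M'$, equal to the identity on $\Gamma$, such that
\begin{equation}\label{estimate}
\|\beta^*g'-g\|_{C^k(M)}\le C\delta .
\end{equation}
\end{theorem}

The plan of the proof is taken from the work of Belishev and Korikov \cite{BK} and, in particular, of Korikov \cite{Ko} on the Dirichlet-to-Neumann map. In \cite{Ko}, the traces of holomorphic functions on an auxiliary space (the orientable double cover) form the null set of a map built from the data. This null set is stable under perturbations because its codimension is fixed by the topology. Hence every holomorphic function on the reference space induces one on the unknown space, and the induced embedding yields the diffeomorphism. All the constants come from the reference surface, which is the feature we need.

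Our auxiliary space is the unit circle bundle, and holomorphic functions are replaced by fibrewise holomorphic first integrals of the geodesic flow. Two difficulties arise. First, the equation for their traces is overdetermined, its null space has infinite codimension, and a general perturbation may destroy it. We show that, for {\it every} simple metric, the equation is equivalent to its projection onto one fixed space, and that the projected operator is surjective. Second, we have to recover the metric and not only a complex structure. To this end, we identify the fibres of the unknown circle bundle with the solutions of a stable Riemann--Hilbert problem.

Holomorphic first integrals go back to \cite{PU}, and holomorphic integrating factors to \cite{SaU}. Their interpretation as functions on a complex surface, together with a form of Lemma \ref{solv}, is due to Bohr and Paternain \cite{BP}; local coordinates on that surface are studied in \cite{BMP}. The recovery of a surface as a family of holomorphic discs is an idea of LeBrun and Mason \cite{LM}. No twistor theory is used below.

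\section{Preliminaries}
Throughout, $(M,g)$ is a simple surface. Objects associated with $(M',g')$ carry primes.

\paragraph{The angle function.}
Parametrize $\Gamma$ by $x\in\mathbb R/\pi\mathbb Z$, orient the surface so that $\partial_x$ is the positive direction of its boundary, and put $\ell(x)=|\partial_x|_g$. For $x<y<x+\pi$, let $\gamma_{xy}$ be the geodesic from $x$ to $y$, and let $\theta(x,y)\in(0,\pi)$ be its angle with $\partial_x$ at $x$. Extend $\theta$ to $\mathbb R^2$ by $\theta(x,x)=0$ and $\theta(x,y+\pi)=\theta(x,y)+\pi$. Then $\theta$ is smooth and $\theta_y>0$. Off the lines $y-x\in\pi\mathbb Z$, this expresses the absence of conjugate points; on them, it expresses the strict convexity. For $x<y<x+\pi$, the first variation formula gives
\begin{equation}\label{firstvar}
\partial_xd=-\ell\cos\theta,\qquad \varpi:=\partial_x\partial_yd=\ell\,\theta_y\sin\theta .
\end{equation}
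The Liouville measure on the set of oriented geodesics is $\varpi\,dxdy$. Put
$$t:=\|\theta'-\theta\|_{C^{2k+10}}+\|\ell'-\ell\|_{C^{2k+10}}.$$

\begin{lemma}\label{data}
If $\delta$ is small, then $t\le C\delta$.
\end{lemma}
\begin{proof}
It suffices to consider the strip $|y-x|\le\pi/2$. There, $d^2=(y-x)^2\varrho^2$ with smooth $\varrho>0$, and
$$\ell(x)=\varrho(x,x),\quad \cos\theta=-\ell^{-1}\partial_x[(y-x)\varrho],\quad \sin\theta=(y-x)\Big[\frac{1-\cos^2\theta}{(y-x)^2}\Big]^{1/2}.$$
The last bracket is smooth and positive. The same formulas hold with primes. By Taylor's formula, each of the two divisions by $(y-x)^2$ costs two derivatives, and $\partial_x$ costs one.
\end{proof}

\paragraph{First integrals.}
Let $SM$ be the unit circle bundle and $X$ the geodesic vector field. Let $V$ generate the rotation of the fibres, and let $X_\perp(p,v)$ be the horizontal lift of $v$ turned by a right angle. Choose a positively oriented isothermal coordinate $z: M\to\mathbb C$, so that $g=e^{2\omega}|dz|^2$, and let $\varphi$ be the Euclidean angle of a unit vector. A function on $SM$ splits into {\it modes}, $u=\sum_ju_j$ with $Vu_j=iju_j$. We have $X=\eta_++\eta_-$, where
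\begin{equation}\label{eta}
\eta_+=e^{i\varphi-\omega}(\partial_z+i\omega_z\partial_\varphi),\qquad
\eta_-=e^{-i\varphi-\omega}(\partial_{\bar z}-i\omega_{\bar z}\partial_\varphi)
\end{equation}
raise and lower the mode by one \cite[Chapter 6]{PSU}. Functions and $1$-forms on $M$ are regarded as functions on $SM$; for instance, $dz=e^{i\varphi-\omega}$. The words {\it even} and {\it odd} refer to the map $v\mapsto-v$.

Denote by $\mathscr O_j$ the space of smooth functions containing only the modes $j,j+2,j+4,\dots$. A {\it first integral} is a smooth solution of $Xu=0$. It is {\it holomorphic} if it belongs to $\mathscr O_0$ or $\mathscr O_1$. By (\ref{eta}), in the first case $u_0$ is a holomorphic function, and in the second case $u_1$ is a holomorphic $1$-form.

The {\it trace} $\Tr u(x,y)$ is the value of $u$ at the vector over $x\in\Gamma$ that makes the angle $\theta(x,y)$ with $\partial_x$. Put $(\sigma W)(x,y)=W(y,x)$. For $x<y<x+\pi$, the pairs $(x,y)$ and $(y,x)$ represent the initial and final vectors of $\gamma_{xy}$. We use two results of Pestov and Uhlmann \cite[Lemma 1.1 and Theorem 1.4]{PU}; see also \cite[Chapters 5 and 8]{PSU}.
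\begin{enumerate}[(PU1)]
\item A function constant along geodesics is smooth on $SM$ if and only if its restriction to $\partial SM$ is smooth. Thus $\Tr$ is a bijection from the first integrals onto the smooth functions $W$ with $\sigma W=W$ and with periods $(\pi,\pi)$ and $(0,2\pi)$.
\item For every $f\in C^\infty(M)$ there is a first integral $u$ with $u_0=f$.
\end{enumerate}
Note that the space of traces in (PU1) does not depend on the metric.

\begin{lemma}\label{solv}
There are first integrals $u^\circ\in\mathscr O_1$ and $w^\circ\in\mathscr O_0$ with $u^\circ_1=dz$ and $w^\circ_0=z$, such that multiplication by $u^\circ$ is a bijection $\mathscr O_j\to\mathscr O_{j+1}$. Moreover, $X\mathscr O_{j+1}=\mathscr O_j$ for all $j\in\mathbb Z$.
\end{lemma}
\begin{proof}
Let $F\in\mathscr O_1$. Extending $F$ to a larger non-trapping surface and integrating along geodesics, we find a smooth solution of $X\chi=F$. We may take $\chi$ even and, by (PU2), with $\chi_0=0$. Then $X\sum_{j\ge2}\chi_j=F$. Hence $X\mathscr O_2=\mathscr O_1$.

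By (\ref{eta}), $X(dz)=-2(\eta_+\omega)dz$ and $Xz=\eta_+z$. Choose $Y_1,Y_2\in\mathscr O_2$ with $XY_1=2\eta_+\omega$ and $XY_2=-\eta_+z$, and put $u^\circ=e^{Y_1}dz$, $w^\circ=z+Y_2$. Multiplication by $u^\circ$ commutes with $X$, so the equality $X\mathscr O_2=\mathscr O_1$ implies the others.
\end{proof}

The next lemma provides first integrals adapted to one fibre.

\begin{lemma}\label{chart}
For every interior point $p$ of $M$ there are first integrals $u\in\mathscr O_1$ and $w\in\mathscr O_0$ such that, on the fibre over $p$,
$$u=e^{i\varphi},\qquad w=0,\qquad X_\perp w=e^{i\varphi}E(\varphi),$$
where $E$ and $1/E$ are smooth and contain only even nonnegative modes.
\end{lemma}
\begin{proof}
Take the orthonormal frame parallel along the geodesics issuing from $p$. Let $\psi$ be the angle in this frame, normalized by $\psi=\varphi$ over $p$, and let $\xi$ be the corresponding complex normal coordinate. Put $h=\Im(\bar\xi e^{i\psi})$. The set $\{h=0\}$ consists of the vectors tangent to the geodesics through $p$. On this set $dh\ne0$, since $Vh\neq0$ there if $\xi\ne0$, while $X_\perp h=-1$ over $p$. Both $Xh$ and $X\psi$ vanish on this set. Hence
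$$Xh=\alpha h,\qquad X\psi=\kappa h$$
with smooth $\alpha,\kappa$. The function $Xh$ has only the modes $0,\pm2$, and $X\psi$ has only the modes $\pm1$. Dividing trigonometric polynomials on the fibres with $\xi\neq0$, we see that $\alpha$ has only the modes $\pm1$ and that $\kappa$ is a function on $M$.

By Lemma \ref{solv}, there are $Y\in\mathscr O_0$ and $\chi\in\mathscr O_2$ with $XY=\alpha$ and $X\chi=i\kappa e^{i\psi+Y}$. Since $X(he^{-Y})=0$, the functions
$$w=he^{-Y}u^\circ\in\mathscr O_0,\qquad u=e^{i\psi}-he^{-Y}\chi\in\mathscr O_1$$
are first integrals. They have the required properties with $E=-e^{-Y-i\varphi}u^\circ$.
\end{proof}

\paragraph{The ray transform and an indefinite form.}
Traces of odd functions form the space $\mathscr F$ of smooth functions that change sign under $x\mapsto x+\pi$ and under $y\mapsto y+\pi$. Its elements are the series $F=\sum F_{ab}e^{i(ax+by)}$ with odd $a,b$. Let $\Pi^x_\pm$ and $\Pi^y_\pm$ be the projections onto the terms with $\pm a>0$ and $\pm b>0$, respectively. Let $\Pi$ be the projection onto the terms with $ab<0$; it commutes with $\sigma$. Introduce the form
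\begin{equation}\label{form}
\mathfrak b(F):=-\int_0^\pi\!\!\int_0^\pi\partial_xF\,\partial_y\overline F\,dxdy=-\pi^2\sum ab\,|F_{ab}|^2 .
\end{equation}
None of these objects depends on the metric. The metric enters through the projections $P_\pm$ of $\mathscr F$, which keep the positive or negative Fourier modes of $F(x,\cdot)$ with respect to the variable $\theta(x,\cdot)$.

For $f\in C^\infty(M)$, let $If$ be the antisymmetric element of $\mathscr F$ equal to $\int_{\gamma_{xy}}f$ for $x<y<x+\pi$. If $u$ is an odd first integral and $U=\sum_{j<0}u_j$, then $XU=\eta_+u_{-1}$ is a function $f$ on $M$. Integration along $\gamma_{xy}$ gives
\begin{equation}\label{jump}
(\sigma-1)P_-\Tr u=If,\qquad f=\eta_+u_{-1}.
\end{equation}
Every $f\in C^\infty(M)$ arises in this way. Indeed, by Lemma \ref{solv} there are $U_1,U_2\in\mathscr O_1$ with $XU_1=\bar f$ and $XU_2=-f$, and we take $u=\overline{U_1}+U_2$.

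The following inequality is due to Mukhometov \cite{Mu1}. We recall its proof.

\begin{lemma}\label{mukh}
For every $f\in C^\infty(M)$, one has $\mathfrak b(If)\ge2\pi\|f\|^2_{L^2(M)}$.
\end{lemma}
\begin{proof}
We may assume that $f$ is real. For $x\in\Gamma$ and $p\in M$, let $U(x,p)$ be the integral of $f$ along the geodesic from $x$ to $p$, and let $e$ be the final vector of this geodesic. For interior $p$, the angle $\phi$ of $e$ increases by $2\pi$ as $x$ runs over $\Gamma$. Write $\nabla_pU=fe+he^\perp$. Then
$$\det(\nabla_pU,\partial_x\nabla_pU)=(f^2+h^2)\,\partial_x\phi+\partial_x(fh).$$
The integral of the right-hand side over $x$ is at least $2\pi f^2$. The left-hand side times the area form equals $-d_p(\partial_xU\,d_pU)$. Apply the Stokes formula in domains bounded by curves parallel to $\Gamma$, and integrate over $x$. The first derivatives of $U$ are bounded, because $U$ is the distance times a smooth function. Hence the boundary terms converge to $\mathfrak b(If)$ as the curves approach $\Gamma$.
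\end{proof}

Let $\mathscr M$ be the space of $J\in\mathscr F$ with $\sigma J=-J$ and $\Pi J=J$. The form $\mathfrak b$ is positive definite on $\mathscr M$. The next lemma shows that the range of $I$ is large enough to detect all of $\mathscr M$.

\begin{lemma}\label{maximal}
If $J\in\mathscr M$ is orthogonal in $L^2(dxdy)$ to $If$ for all $f\in C^\infty(M)$, then $J=0$.
\end{lemma}
\begin{proof}
We may assume that $J$ is real. Write $J=\partial_x\partial_yK$ with real $K\in\mathscr M$. Since $J$ vanishes for $y-x\in\pi\mathbb Z$, the ratio $J/\varpi$ is bounded on $x<y<x+\pi$. Let $w$ be the function on $SM$ equal to $(J/\varpi)(x,y)$ along $\gamma_{xy}$. It is even, because $J$ and $\varpi$ are invariant under $(x,y)\mapsto(y,x+\pi)$. By Santal\'o's formula, the hypothesis means that $\int_{SM}wf=0$ for all $f$, that is, $w_0=0$.

The symmetries of $K$ give
$$2K(x,y)=\int_x^y\!\int_y^{x+\pi}J(x_1,y_1)\,dy_1dx_1,\qquad x<y<x+\pi .$$
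The right-hand side is the integral of $w$, with respect to the Liouville measure, over the geodesics crossing $\gamma_{xy}$ from one side. In terms of the arc length $s$ on $\gamma_{xy}$ and the crossing angle $\phi$, this measure is $|\sin\phi|\,d\phi\,ds$, as in Crofton's formula. Since $w$ is even, $K(x,y)$ is the integral along $\gamma_{xy}$ of the function
$$H(p,\varphi)=\frac14\int_0^{2\pi}w(p,\varphi+\phi)|\sin\phi|\,d\phi=\sum_{j\ \rm even}\frac{w_j}{1-j^2}.$$
Integrating by parts in (\ref{form}) and using Santal\'o's formula again, we get
$$\mathfrak b(K)=\int_0^\pi\!\!\int_0^\pi KJ\,dxdy=\int_{SM}Hw=\sum_{j\ \rm even,\ j\ne0}\frac{\|w_j\|^2_{L^2(SM)}}{1-j^2}\le0 .$$
As $K\in\mathscr M$, this forces $K=0$.
\end{proof}

\paragraph{Plan of the proof.}
From now on, $t$ is small, and all constants depend only on $(M,g)$, on $k$, and on finitely many first integrals of $g$ fixed independently of $g'$. The statements above are applied to $g'$ as well, but never with a constant that depends on $g'$.

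In Section \ref{sec conn}, we show that a holomorphic first integral of $g$ induces an exactly holomorphic first integral of $g'$ with a close trace. In Section \ref{sec fibres}, we regard the fibres of $SM$ and $SM'$ as loops in one space of geodesics and use the induced integrals to prove that these loops are close. In Section \ref{sec diffeo}, we read off $g'$ from the loops and construct $\beta$. Section \ref{sec gen} treats the scattering relation.

\section{Connection between spaces of holomorphic first integrals}\label{sec conn}
Let $\mathscr S$ be the space of $W\in\mathscr F$ with $\sigma W=W$. By (PU1), it is the space of traces of odd first integrals of any simple metric. Denote the closures of $\mathscr F,\mathscr S,\mathscr M$ in the Sobolev space $H^s$ of the torus by $\mathscr F^s,\mathscr S^s,\mathscr M^s$. The main object of this section is the operator
$$T:=\Pi(1-\sigma)P_-:\ \mathscr S\to\mathscr M .$$

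\begin{lemma}\label{null}
If $W\in\mathscr S$ and $TW=0$, then $P_+W$ is the trace of a first integral from $\mathscr O_1$.
\end{lemma}
\begin{proof}
Let $W=\Tr u$ and $f=\eta_+u_{-1}$. By (\ref{jump}), $\Pi If=0$. Then $\mathfrak b(If)\le0$ by (\ref{form}), and $f=0$ by Lemma \ref{mukh}. Therefore $\sum_{j<0}u_j$ is a first integral, and so is $\sum_{j>0}u_j$.
\end{proof}

\paragraph{Preliminary estimates.}
Let $\mathscr K$ be the class of operators
$$(KF)(x,y)=\int_0^\pi\varkappa(x,y,y_1)F(x,y_1)\,dy_1$$
with a smooth kernel that is $\pi$-periodic in $x$ and $\pi$-antiperiodic in $y$ and $y_1$. For integer $s\geq0$, the norm of $K$ on $\mathscr F^s$ is at most $C_s\|\varkappa\|_{C^s}$. The class $\mathscr K$ is closed under products, adjoints, and multiplication by $\Pi^y_\pm$. An operator is called {\it smoothing} if it has a smooth kernel in all four variables. We put $n=2k+8$.

\begin{lemma}\label{class}
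The following statements hold.
\begin{enumerate}[a{\rm)}]
\item $P_\pm-\Pi^y_\pm\in\mathscr K$, and $\|P'_\pm-P_\pm\|_{\mathscr F^n\to\mathscr F^n}\le Ct$.
\item For $K,K_1\in\mathscr K$, the operators $K\sigma K_1$ and $[\Pi^x_\pm,K]$ are smoothing.
\item There are $K_\pm\in\mathscr K$ such that $\Pi^y_\pm K_\pm=0$ and $P_\mp(\Pi^y_\pm+K_\pm)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
a) We have $\Pi^y_\pm=(1\pm i\mathcal H)/2$, where $\mathcal H$ has the principal value kernel $1/(\pi\sin(y-y_1))$ on $[0,\pi]$. Write $\sin(\theta(x,y)-\theta(x,y_1))=\Theta\sin(y-y_1)$. The function $\Theta$ is smooth and positive, and equals $\theta_y$ for $y_1=y$. Hence $P_\pm-\Pi^y_\pm$ has the smooth kernel
$$\pm\frac{i}{2\pi}\,\frac{\theta_y(x,y_1)/\Theta-1}{\sin(y-y_1)} .$$
Each of the two divisions by the sine costs one derivative. So the kernels for $g$ and $g'$ differ in $C^n$ by at most $C\|\theta'-\theta\|_{C^{n+2}}\le Ct$.

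b) The kernel of $K\sigma K_1$ is a product of two smooth kernels. The kernel of the commutator is a constant multiple of $(\varkappa(x_1,y,y_1)-\varkappa(x,y,y_1))/\sin(x-x_1)$.

c) This is the usual conformal welding argument. By a), the operator $B=\Pi^y_-P_-+\Pi^y_+P_+$ belongs to $1+\mathscr K$. Fix $x$. For a smooth function $F(y)$, the number $(2\pi i)^{-1}\int_0^{2\pi}\overline F\,dF$ equals $\sum j|F_j|^2$, whether the coefficients $F_j$ are taken with respect to $y$ or to $\theta(x,\cdot)$. Hence no nonzero smooth function lies in the ranges of both $P_\pm$ and $\Pi^y_\mp$. If $BF=0$, then $F$ is smooth and $\Pi^y_\pm P_\pm F=0$ for both signs, so $F=0$. By the Fredholm alternative, $B$ is invertible for every $x$, and $B^{-1}\in1+\mathscr K$.

Put $K_\pm=B^{-1}\Pi^y_\pm-\Pi^y_\pm$. The function $F=B^{-1}\Pi^y_\pm G$ is smooth for smooth $G$, and satisfies $\Pi^y_\mp P_\mp F=0$ and $\Pi^y_\pm P_\pm F=\Pi^y_\pm G$. Thus $P_\mp F=0$ and $\Pi^y_\pm F=\Pi^y_\pm G$, as required.
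\end{proof}

\paragraph{Auxiliary lemma.}
The next statement takes the place of the equality of codimensions in \cite{Ko}.

\begin{lemma}\label{right}
There is a linear operator $R$, bounded from $\mathscr M^s$ to $\mathscr S^s$ for every integer $s\ge0$, such that $TR=1$.
\end{lemma}
\begin{proof}
For $J\in\mathscr M$, put $J_+=\Pi^x_+\Pi^y_-J$ and $J_-=\sigma J_+$. Then $J=J_+-J_-$ and $J_-=\Pi^x_-\Pi^y_+J_-$. Define
$$Y=K_-J_++K_+J_-,\qquad R_0J=(1+\sigma)(J_++Y).$$
Equivalently,
$$R_0J=(\Pi^y_-+K_-)J_++(\Pi^y_++K_+)J_-+\sigma Y .$$
Write $\equiv$ for equality up to a smoothing operator applied to $J$. By Lemma \ref{class}, c), the projection $P_-$ preserves the first summand and annihilates the second. By a) and b),
$$P_-\sigma Y\equiv\Pi^y_-\sigma Y=\sigma\Pi^x_-Y\equiv\sigma K_+J_- .$$
Thus $P_-R_0J\equiv J_++K_-J_++\sigma K_+J_-$, and
$$(1-\sigma)P_-R_0J\equiv J+(1-\sigma)(K_-J_+-K_+J_-).$$
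By b) and c), $K_-J_+\equiv\Pi^x_+\Pi^y_+K_-J_+$ and $K_+J_-\equiv\Pi^x_-\Pi^y_-K_+J_-$. Both right-hand sides are annihilated by $\Pi$. Therefore $TR_0=1+S$, where $S$ is smoothing.

Suppose that $J\in\mathscr M^0$ is orthogonal to $T\mathscr S$. Then $J=-S^*J$ is smooth. By (\ref{jump}) and the remark following it, $J$ is orthogonal to all $If$. Hence $J=0$ by Lemma \ref{maximal}. So $T\mathscr S$ is dense in $\mathscr M^0$.

The range of $1+S$ in $\mathscr M^0$ is closed and has finite codimension. Choose $W_1,\dots,W_q\in\mathscr S$ such that the $TW_i$ form a basis of a complement of it. Every $J\in\mathscr M^0$ can be written as $J=(1+S)J_1+\sum c_iTW_i$, where $J_1\in\mathscr M^0$ and $c_i\in\mathbb C$ depend linearly and boundedly on $J$. The difference $J_1-J$ is smooth, and each of its Sobolev norms is bounded by a multiple of $\|J\|_{L^2}$. It remains to put $RJ=R_0J_1+\sum c_iW_i$.
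\end{proof}

\paragraph{Constructing the induced first integrals.}

\begin{prop}\label{induced}
Let $j\in\{0,1\}$, and let $u\in\mathscr O_j$ be a first integral of $g$. For small $t$, there is a first integral $u'\in\mathscr O'_j$ of $g'$ with
\begin{equation}\label{traces}
\|\Tr'u'-\Tr u\|_{H^n}\le C_ut .
\end{equation}
\end{prop}
\begin{proof}
Let $j=1$ and $W=\Tr u$. Then $P_-W=0$ and $TW=0$. If $t=0$, then $P'_\pm=P_\pm$, and Lemma \ref{null} applies to $W$ for the metric $g'$. So assume that $t>0$.

By Lemma \ref{class}, a), we have $\|T'-T\|_{\mathscr S^n\to\mathscr M^n}\le Ct$. Hence $T'R=1+(T'-T)R$ has an inverse of norm at most $2$ on $\mathscr M^n$. The function
$$W_1=W-R(T'R)^{-1}T'W\in\mathscr S^n$$
satisfies $T'W_1=0$ and $\|W_1-W\|_{H^n}\le C_ut$.

Let $R'$ be the operator of Lemma \ref{right} for $g'$. If smooth functions $W_2\in\mathscr S$ tend to $W_1$ in $H^n$, then the smooth functions $W_3=W_2-R'T'W_2$ also tend to $W_1$, and $T'W_3=0$. Only the finiteness of the norm of $R'$ is used here. Choose $W_3$ with $\|W_3-W_1\|_{H^n}\le t$. By Lemma \ref{null} for $g'$, the function $P'_+W_3$ is the trace of a first integral $u'\in\mathscr O_1'$. Since $P_+W=W$, estimate (\ref{traces}) follows from Lemma \ref{class}, a).

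Now let $j=0$. Apply the case already proved to $u^\circ$ and $uu^\circ$. The trace of $u^{\circ\prime}$ is uniformly close to that of $u^\circ$, so $u^{\circ\prime}$ has no zeros on $SM'$. Its winding number is $1$ on the fibres over $\Gamma$, and hence on all fibres. By the argument principle, the holomorphic extension of $e^{-i\varphi}u^{\circ\prime}$ from any fibre into the unit disc has no zeros. Therefore $u'=(uu^\circ)'/u^{\circ\prime}$ is a first integral in $\mathscr O'_0$. It satisfies (\ref{traces}) because $H^n$ is an algebra.
\end{proof}

We note for later use that the same winding argument shows that the $1$-form $u_1^{\circ\prime}$ has no zeros on $M'$.

\section{Closeness of fibres}\label{sec fibres}
Embed $M$ in the interior of a simple surface $M_1$. Choose the coordinate $z$ on $M_1$ and identify $M_1$ with its image in $\mathbb C$. In this section and the next, Lemmas \ref{solv} and \ref{chart} are applied to $M_1$, and the resulting first integrals are restricted to $SM$ when Proposition \ref{induced} is used. We put $r=k+3$.

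\subsection{Fibres as loops in the space of geodesics}
Let $\mathscr G$ be the space of oriented geodesics of $M_1$ that meet its interior. It is an open annulus, which we embed in $\mathbb R^3$. The natural projection $\mathfrak p: S(\operatorname{int}M_1)\to\mathscr G$ is a submersion with kernel spanned by $X$. First integrals on $SM_1$ are smooth functions on $\mathscr G$, and their parity is the parity under the reversal of geodesics.

Let $\mathscr X$ be the Hilbert manifold of $H^1$ loops $c:\mathbb R/2\pi\mathbb Z\to\mathscr G$ such that $c(\varphi+\pi)$ is the reverse of $c(\varphi)$. Distances in $\mathscr X$ are measured in $H^1(\mathbb R/2\pi\mathbb Z;\mathbb R^3)$. The fibre over $\zeta\in\operatorname{int}M_1$ gives the loop $c_\zeta(\varphi)=\mathfrak p(\zeta,\varphi)$.

Define $\mathfrak p': SM'\to\mathscr G$ as the map constant along the geodesics of $g'$ with $\Tr'\mathfrak p'=\Tr\mathfrak p$. It sends a geodesic of $g'$ to the geodesic of $g$ with the same endpoints on $\Gamma$, and it is smooth by (PU1). Thus the fibres of $SM'$ also give elements of $\mathscr X$.

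\begin{lemma}\label{descent}
Let $u$ be a holomorphic first integral on $SM_1$, and let $u'$ be given by Proposition \ref{induced}. There is a function $D_u$ on $\mathscr G$, of the same parity as $u$ and supported in a fixed compact set, such that
$$u'=(u+D_u)\circ\mathfrak p',\qquad\|D_u\|_{C^r}\le C_ut .$$
\end{lemma}
\begin{proof}
The function $F=\Tr'u'-\Tr u$ is $\sigma$-invariant, and $\|F\|_{C^{2r}}\le C_ut$ because $n=2r+2$. By strict convexity, the map $\mathfrak p|_{\partial SM}$ has a fold along the vectors tangent to $\Gamma$ and is a local diffeomorphism elsewhere \cite[Section 5.2]{PSU}. Its fibres are the orbits of $\sigma$. Near the fold, it has the form $(s_1,s_2)\mapsto(s_1,s_2^2)$ in suitable coordinates. By Whitney's theorem \cite{Wh}, a $C^{2r}$ function even in $s_2$ is a $C^r$ function of $(s_1,s_2^2)$, with a bound on the norm. Hence $F$ descends to the compact annulus $\mathfrak p(SM)$ with $C^r$ norm at most $C_ut$. Extend it by a fixed extension operator and take the part of the required parity. The equality for $u'$ holds on $\partial SM'$, and both sides are constant along geodesics.
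\end{proof}

\subsection{Local rigidity of the loops}
Fix $p\in M$, and let $u,w$ be the first integrals of Lemma \ref{chart}. Let $D$ be a quadruple of $C^r$ functions on $\mathscr G$, supported in the above compact set and having the parities of $u,w,u^\circ,w^\circ$. Denote the sums of these first integrals with the components of $D$ by $\tilde u,\tilde w,\tilde u^\circ,\tilde w^\circ$. Write $[F]_j$ for the $j$-th Fourier coefficient of a function on the circle. Consider the system
\begin{align}
&[\tilde w\circ c]_j=0\quad(j\le-2),&&[\tilde u\circ c]_j=0\quad(j\le-1),\label{disc}\\
&[\tilde w^\circ\circ c]_0=\zeta,&&\Im[\tilde u^\circ\circ c]_1=0\label{norm}
\end{align}
for $c\in\mathscr X$. Equations (\ref{disc}) say that $(\tilde w,\tilde u)\circ c$ bounds a holomorphic disc in $\mathbb C^2$, and (\ref{norm}) are normalizations. For $D=0$, the loop $c_\zeta$ is a solution, and $[u^\circ\circ c_\zeta]_1=e^{-\omega(\zeta)}$.

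\begin{lemma}\label{ift}
There are an open disc $B\ni p$ and numbers $\rho,C>0$ such that, for $\zeta\in B$ and $\|D\|_{C^r}\le\rho/C$, system {\rm(\ref{disc}), (\ref{norm})} has exactly one solution $c(\zeta,D)$ within distance $\rho$ of $c_\zeta$. Moreover, with $Q(\zeta,D):=[\tilde u^\circ\circ c(\zeta,D)]_1$,
\begin{equation}\label{iftest}
\operatorname{dist}(c(\zeta,D),c_\zeta)+\|Q(\cdot,D)-e^{-\omega}\|_{C^k(B)}\le C\|D\|_{C^r}.
\end{equation}
\end{lemma}
\begin{proof}
We regard the left-hand sides of (\ref{disc}) as an even and an odd $H^1$ function with negative modes only. Since $r=k+3$, the composition $(F,c)\mapsto F\circ c$ is of class $C^{k+1}$ from $C^r\times\mathscr X$ to $H^1$. So the system is given by a $C^{k+1}$ map of $(c,\zeta,D)$. We show that its derivative in $c$ at $(c_p,p,0)$ is an isomorphism.

A tangent vector to $\mathscr X$ at $c_p$ has the form $d\mathfrak p(\nu X_\perp+\tau V)$, where $\nu(\varphi)$ and $\tau(\varphi)$ are real $H^1$ functions, $\nu$ has only odd modes, and $\tau$ has only even modes. By Lemma \ref{chart}, the corresponding variations of $w\circ c$ and $u\circ c$ are
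$$\nu e^{i\varphi}E\qquad\text{and}\qquad i\tau e^{i\varphi}+\nu X_\perp u .$$
Multiplication by $E$ is an automorphism of the space of even functions modulo those with nonnegative modes. Hence prescribing the negative modes of the first variation is equivalent to prescribing $[\nu]_j$ for $j\le-3$. As $\nu$ is real, this leaves only $[\nu]_{-1}\in\mathbb C$ free. Once $\nu$ is chosen, prescribing the negative modes of the second variation is equivalent to prescribing $[\tau]_j$ for $j\le-2$. This leaves only $[\tau]_0\in\mathbb R$ free. Thus the linearization of (\ref{disc}) is surjective, with kernel of real dimension three.

For $D=0$, the loops $c_\zeta(\cdot+\varphi_0)$ form a three-parameter family of solutions of (\ref{disc}). On this family, the left-hand sides of (\ref{norm}) equal $\zeta$ and $e^{-\omega(\zeta)}\sin\varphi_0$. They are local coordinates near $(\zeta,\varphi_0)=(p,0)$. So the family is tangent to the whole kernel, and the linearization of (\ref{norm}) is invertible on that kernel.

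The implicit function theorem now gives a locally unique solution $c(\zeta,D)$ of class $C^{k+1}$, with $c(\zeta,0)=c_\zeta$. The derivatives of $c$ and $Q$ of order at most $k+1$ are bounded near $(p,0)$. The mean value theorem in $D$ yields (\ref{iftest}).
\end{proof}

\subsection{Identifying the fibres of $SM'$}
Cover $M$ by finitely many discs $B_1,\dots,B_q$ from Lemma \ref{ift}, and let $\rho$ be the least of the corresponding numbers. Apply Proposition \ref{induced} and Lemma \ref{descent} to $u^\circ$, to $w^\circ$, and to the $q$ pairs $u,w$. We obtain quadruples $D_1,\dots,D_q$ of norm at most $Ct$, all with the same last two components.

Put $Z:=w_0^{\circ\prime}$. This is a holomorphic function on $M'$, smooth up to the boundary. On $\Gamma$, we have
$$Z=\frac1{2\pi}\int_0^{2\pi}\Tr'w^{\circ\prime}\,\theta'_y\,dy,\qquad
u_1^{\circ\prime}(\partial_x)=\frac{\ell'}{2\pi}\int_0^{2\pi}\Tr'u^{\circ\prime}\,e^{-i\theta'}\theta'_y\,dy .$$
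Without primes, the same integrals give $z$ and $\partial_xz$. Hence (\ref{traces}) implies
\begin{equation}\label{bdry}
\|Z-z\|_{C^{k+1}(\Gamma)}+\|u_1^{\circ\prime}(\partial_x)-\partial_xz\|_{C^k(\Gamma)}\le Ct .
\end{equation}
In particular, $Z$ embeds $\Gamma$ as a positively oriented Jordan curve. By the argument principle, $Z$ is a conformal diffeomorphism of $M'$ onto the closed domain $\Omega$ bounded by this curve. For small $t$, the discs $B_i$ cover $\Omega$.

For $p'\in M'$, let $c'_{p'}\in\mathscr X$ be the restriction of $\mathfrak p'$ to the fibre over $p'$. We parametrize it by the $g'$-angle counted from the unit vector on which $u_1^{\circ\prime}$ is positive. This loop depends continuously on $p'$.

\begin{prop}\label{fibres}
For small $t$, one has $c'_{p'}=c(Z(p'),D_i)$ whenever $Z(p')\in B_i$.
\end{prop}
\begin{proof}
By Lemma \ref{descent}, the compositions of $\tilde u,\tilde w,\tilde u^\circ,\tilde w^\circ$ with $c'_{p'}$ are the restrictions of the induced holomorphic first integrals to the fibre over $p'$. Therefore $c'_{p'}$ solves (\ref{disc}), (\ref{norm}) with $D=D_i$ and $\zeta=Z(p')$, for every $i$.

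Consider the continuous function $\Delta(p')=\operatorname{dist}(c'_{p'},c_{Z(p')})$ on $M'$. By Lemma \ref{ift},
\begin{equation}\label{gap}
\Delta(p')\le\rho\quad\Longrightarrow\quad\Delta(p')\le Ct .
\end{equation}
For $x\in\Gamma$, the loops $c'_x$ and $c_{z(x)}$ are two parametrizations of the curve $y\mapsto\Tr\mathfrak p(x,y)$. The parameters are $\theta'(x,y)$ and $\theta(x,y)$, shifted by the arguments of $u_1^{\circ\prime}(\partial_x)$ and $\partial_xz$, respectively. Thus (\ref{bdry}) gives $\Delta\le Ct$ on $\Gamma$.

Take $t$ so small that $Ct<\rho/2$. By (\ref{gap}), the function $\Delta$ takes no values in $[\rho/2,\rho]$. Since $M'$ is connected, $\Delta<\rho/2$ everywhere. The uniqueness in Lemma \ref{ift} completes the proof.
\end{proof}

\section{Constructing a near-isometric diffeomorphism}\label{sec diffeo}
\subsection{Completing the proof of Theorem \ref{main}}
Use $\zeta=Z$ as a coordinate on $M'$ and write
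$$g'=e^{2\omega'(\zeta)}|d\zeta|^2,\qquad u_1^{\circ\prime}=A(\zeta)\,d\zeta,\qquad\zeta\in\Omega .$$
The function $A$ is holomorphic and smooth up to $\partial\Omega$. By (\ref{bdry}), its boundary value $u_1^{\circ\prime}(\partial_x)/\partial_xZ$ differs from $1$ by at most $Ct$ in $C^k(\Gamma)$. The boundary values of the complex derivatives of $A$ are obtained by repeatedly applying $(\partial_xZ)^{-1}\partial_x$. So the maximum principle gives
\begin{equation}\label{A}
\|A-1\|_{C^k(\Omega)}\le Ct .
\end{equation}
By the choice of the parameter on $c'_{p'}$, the first Fourier coefficient of $\tilde u^\circ\circ c'_{p'}$ is $|A|e^{-\omega'}$. Hence Proposition \ref{fibres} yields
$$e^{\omega'(\zeta)}=\frac{|A(\zeta)|}{Q(\zeta,D_i)},\qquad\zeta\in\Omega\cap B_i .$$
Together with (\ref{iftest}) and (\ref{A}), this implies
\begin{equation}\label{factor}
\|\omega'-\omega\|_{C^k(\Omega)}\le Ct .
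\end{equation}

Extend $Z-z$ from $\Gamma$ to $M$ so that it is constant along the normals in a fixed collar, and multiply the result by a fixed cutoff function equal to $1$ near $\Gamma$. Adding $z$, we obtain a smooth map $\Phi: M\to\mathbb C$ with $\Phi=Z$ on $\Gamma$. By (\ref{bdry}), $\|\Phi-z\|_{C^{k+1}(M)}\le Ct$. For small $t$, this map is an embedding, and its image is $\Omega$. Put $\beta=Z^{-1}\circ\Phi$. Then $\beta: M\to M'$ is a diffeomorphism fixing $\Gamma$, and
$$\beta^*g'=e^{2\omega'\circ\Phi}|d\Phi|^2 .$$
Since $\omega$ is smooth on $M_1$, estimate (\ref{factor}) gives
\begin{equation}\label{test}
\|\beta^*g'-g\|_{C^k(M)}\le Ct .
\end{equation}
In view of Lemma \ref{data}, Theorem \ref{main} is proved. \qed

\subsection{Stability estimates}
In the following consequences of Theorem \ref{main}, all hypotheses other than simplicity concern the measured function only.

\begin{prop}
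Let $(M,g)$ be a simple surface with boundary $\Gamma$.
\begin{enumerate}[a{\rm)}]
\item If $(M^{(i)},g^{(i)})$ are simple surfaces with boundary $\Gamma$ whose squared boundary distances converge to $d^2$ in $C^\infty(\Gamma\times\Gamma)$, then there are diffeomorphisms $\beta_i: M\to M^{(i)}$ fixing $\Gamma$ such that $\beta_i^*g^{(i)}\to g$ in $C^\infty(M)$.
\item Let $l>m=2k+15$ and $L>0$. If $(M',g')$ is simple, $\|d'^2\|_{C^l}\le L$, and $\|d'-d\|_{C^0}$ is small enough, then
$$\|\beta^*g'-g\|_{C^k(M)}\le C\|d'-d\|_{C^0(\Gamma\times\Gamma)}^{1-m/l}$$
for a diffeomorphism $\beta$ fixing $\Gamma$. The constant and the smallness condition depend only on $(M,g)$, $k$, $l$, and $L$.
\end{enumerate}
\end{prop}
\begin{proof}
For a), apply Theorem \ref{main} with $k=k(i)$ tending to infinity sufficiently slowly. For b), combine it with the interpolation inequality $\|F\|_{C^m}\le C\|F\|_{C^0}^{1-m/l}\|F\|_{C^l}^{m/l}$ for $F=d'^2-d^2$.
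\end{proof}

The first power of $\delta$ in (\ref{estimate}) cannot be improved. For $g'=(1+s)g$ with small $s>0$, the number $\delta$ is proportional to $s$, and comparing areas shows that $\|\beta^*g'-g\|_{C^0}\ge cs$ for every $\beta$. We do not claim that the number $2k+15$ is optimal. We also do not decide whether $C^0$- or $C^1$-closeness of the boundary distances alone implies Gromov--Hausdorff closeness of general simple surfaces.

\section{Generalizations}\label{sec gen}
For scattering data, the simplicity of the unknown surface follows from the measurements. Let $(M',g')$ be a surface with strictly convex boundary $\Gamma$, of arbitrary topology and not necessarily orientable. Suppose that every geodesic starting on $\Gamma$ returns to $\Gamma$. For $\vartheta\in[0,\pi]$, let $\mathcal Y'(x,\vartheta)$ be the exit point of the geodesic entering at $x$ with angle $\vartheta$ to $\partial_x$. We lift it continuously to $\mathbb R$ so that $\mathcal Y'(x,0)=x$. By strict convexity, $\mathcal Y'$ is smooth. Put
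$$\delta_{\rm sc}:=\|\mathcal Y'-\mathcal Y\|_{C^{2k+10}(\Gamma\times[0,\pi])}+\|\ell'-\ell\|_{C^{2k+10}(\Gamma)} .$$

\begin{theorem}
Let $(M,g)$ be simple and $k\ge0$. There are $\varepsilon,C>0$, depending only on $(M,g)$ and $k$, such that every surface $(M',g')$ as above with $\delta_{\rm sc}\le\varepsilon$ is simple and admits a diffeomorphism $\beta: M\to M'$ fixing $\Gamma$ with $\|\beta^*g'-g\|_{C^k(M)}\le C\delta_{\rm sc}$.
\end{theorem}
\begin{proof}
The function $\mathcal Y(x,\cdot)$ is inverse to $\theta(x,\cdot)$. So, for small $\varepsilon$, we have $\partial_\vartheta\mathcal Y'>0$ and $\mathcal Y'(x,\pi)=x+\pi$. The inequality means that the normal Jacobi field with a simple zero at the entry point does not vanish at the exit point. Hence the number of its zeros between these points is locally constant in $\vartheta\in(0,\pi)$. This number is zero for small $\vartheta$, and therefore for all $\vartheta$. By Sturm's theorem, there are no conjugate points on the geodesics that start on $\Gamma$.

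The vectors tangent to these geodesics, together with the vectors tangent to $\Gamma$, form a subset of $SM'$. It is compact because the exit time is continuous on $\Gamma\times[0,\pi]$, and it is open by strict convexity. Since $SM'$ is connected, this subset is all of $SM'$. Thus $(M',g')$ is simple.

Finally, $\theta'(x,\cdot)$ is inverse to $\mathcal Y'(x,\cdot)$, and $\theta$ is a fixed smooth function. Hence $t\le C\delta_{\rm sc}$, and (\ref{test}) gives the estimate.
\end{proof}

\end{document}
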